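\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\Par}{\mathscr P}
\newcommand{\Si}{\mathfrak S}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bi}{\mathbf i}
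\newcommand{\bl}{\mathbf l}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cont}{\operatorname{cont}}

\begin{document}

\title[Blocks with a gap and Turner doubles]{Blocks of symmetric groups with a gap, cluster doubles and quantum Turner doubles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C08, 20C30, 20G43}

\begin{abstract}
Evseev and Kleshchev proved that RoCK blocks of symmetric groups and Hecke algebras are Morita equivalent to Turner doubles. The RoCK condition requires a wide gap between every two neighboring runners of the abacus. We extend the theorem to an arbitrary non-empty set of gaps. Over $\Z$, such a block is graded Morita equivalent to an explicit algebra glued from the clusters of runners between the gaps. We deduce that, over any field, all but finitely many blocks of each weight are Morita equivalent to blocks of a deformed Turner double of the quiver with one vertex.
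\end{abstract}

\maketitle

\section{Introduction}

Fix a field $\F$ and an element $\bar v\in\F^\times$ of quantum characteristic $e\ge2$. The Hecke algebras $H_N(\bar v)$ of the symmetric groups include the group algebras $\F\Si_N=H_N(1)$. Their blocks are indexed by an $e$-core $\rho$ and a weight $d\ge0$. By \cite{BK,R}, the block with these invariants is $R_{\rho,d}\otimes_\Z\F$, where $R_{\rho,d}$ is a graded cyclotomic KLR algebra of level one.

Display $\rho$ on an abacus with runners $0,\dots,e-1$, carrying $b_0,\dots,b_{e-1}$ beads. The block is \emph{RoCK} if the display can be chosen so that $b_{i+1}-b_i\ge d-1$ for all $i$. Confirming a conjecture of Turner \cite{T}, Evseev and Kleshchev \cite[Theorem A]{EK2} showed that in this case $R_{\rho,d}$ is graded Morita equivalent to the Turner double $D_Q(n,d)$, where $Q$ is a quiver of type $A_{e-1}$ and $n\ge d$. For other blocks one obtains only a derived equivalence, through \cite{CR}. If $e\ge3$ and $d\ge2$, infinitely many blocks of weight $d$ lie outside the Scopes class of the RoCK blocks.

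In this paper we replace the $e-1$ gaps of the RoCK condition by any non-empty set of gaps. A \emph{$d$-clustering} of $\rho$ is a display of $\rho$ together with a division of the runners into consecutive \emph{clusters} of sizes $a_0,\dots,a_\ell>0$, with $\ell\ge1$, such that
\begin{equation}\label{EGap}
b_{i'}-b_i\ge d-1\quad\text{whenever $i$ lies in an earlier cluster than $i'$.}
\end{equation}
Nothing is assumed about the runners within a cluster. On its own, the $k$th cluster displays an $a_k$-core $\rho^k$. Up to Scopes equivalence, all but finitely many blocks of weight $d$ admit a $d$-clustering (Lemma~\ref{LScopes}).

In Section~\ref{SDouble} we attach to a $d$-clustering a graded $\Z$-algebra $D(n,d)_\Z$, which we call the \emph{cluster double}. It is obtained from explicit matrices indexed by tableaux for the separate clusters. It does not change when whole rows of beads are added to a cluster.

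\begin{MainTheorem}\label{TA}
Fix a $d$-clustering of $\rho$, and let $n\ge\sum_k|\rho^k|+d\max_ka_k$. Then the $\Z$-algebras $R_{\rho,d}$ and $D(n,d)_\Z$ are graded Morita equivalent.
\end{MainTheorem}

The RoCK case is $a_0=\dots=a_\ell=1$. The bound then reads $n\ge d$, and the results of \cite{EK2} identify $D(n,d)_\Z$ with $D_Q(n,d)$; see Remark~\ref{RRoCK}.

As a $\Z$-module, the Turner double of the quiver with one vertex is $\bigoplus_tS(n,t)^*\otimes S(n,d-t)$, where $S(n,t)$ is the classical Schur algebra. The next result says that the cluster double for one gap has the same form, with two different quantum Schur algebras.

\begin{MainTheorem}\label{TB}
In the situation of Theorem~\ref{TA}, let $\ell=1$, and let $\F$ be an algebraically closed field in which $a_0a_1\neq0$. Then $D(n,d)_\Z\otimes\F$ has a chain of ideals with successive quotients
\[
S_0(t)^*\otimes S_1(d-t)\qquad(0\le t\le d).
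\]
Here $S_k(t)$ is the block of weight $t$ of a rank $n$ Schur algebra over $\F$ at a primitive $a_k$th root of unity, with core $\rho^0$ for $k=0$ and the conjugate of $\rho^1$ for $k=1$. If $a_k=1$, it is $S(n,t)$.
\end{MainTheorem}

All of these blocks also occur in a single family of algebras, which does not depend on $e$. Let $\cA=\Z[v,v^{-1}]$, let $S_v(n,m)$ be the $v$-Schur algebra over $\cA$, with weight idempotents $\xi_\mu$, and let
\[
\Delta\colon S_v(n,m)\to\bigoplus_{0\le f\le m}S_v(n,f)\otimes S_v(n,m-f)
\]
be the coproduct. For $n\ge m$, define the \emph{quantum Turner double} $\DD(n,m)$ to be the subalgebra of the right hand side generated by the image of $\Delta$ and the idempotents
\[
\varpi_i=\sum_{\mu_i=1,\ \nu_i=0}\xi_\mu\otimes\xi_\nu\qquad(1\le i\le n).
\]
For $n<m$, define it to be the truncation of $\DD(m,m)$ by the sum of the $\Delta(\xi_\mu)$ with $\mu_i=0$ for $i>n$. It is $\cA$-free and has a chain of ideals with quotients $S_v(n,f)^*\otimes S_v(n,m-f)$ (Proposition~\ref{PQuantum}). At $v=1$, the ambient algebra is the generalized Schur algebra of $\Z[c]/(c^2-c)$. The corresponding generators for $\Z[c]/(c^2)$ give the ordinary Turner double \cite[Theorem 7.7]{EK1}; compare also \cite{KM}.

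\begin{MainTheorem}\label{TC}
Every block of a Hecke algebra $H_N(\bar v)$ whose core admits a $d$-clustering, where $d$ is its weight, is Morita equivalent to a block of $\DD(n,m)\otimes_\cA\F$ for some $n,m$, where $v\mapsto\bar v$. The same conclusion holds for all but finitely many blocks of each weight.
\end{MainTheorem}

We do not describe the finitely many remaining blocks. The bound $d-1$ in \eqref{EGap} cannot be lowered in Theorem~\ref{TA}; see Remark~\ref{RSharp}.

The closest earlier result for non-RoCK blocks is due to Munasinghe and Webster \cite{MW}. They show that every block of an Ariki--Koike algebra is Morita equivalent to a steadied quotient of a KLRW algebra of the cyclic quiver with $e$ vertices. In the RoCK case, their model corresponds to the intermediate algebra $C_{\rho,d}$ of \cite{EK2}. The separation into clusters and the double structure are what we add to this picture.

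Several of our tools are borrowed. The Gelfand--Graev idempotents and colored tableaux extend those of \cite{EK2}. Splits and merges come from the quiver Schur algebras of Stroppel and Webster \cite{SW}. Our dots are analogues of the tautological classes of Maksimau and Minets \cite{MM}, who also suggested the study of curves with orbifold points; a cluster of size $a$ plays the role of such a point of order $a$. Seminormal deformations of KLR algebras are due to Hu and Mathas \cite{HM} and Evseev and Mathas \cite{EM}. The comparison with Hecke algebras by invertible polynomials follows \cite{BK,R,MS}. The insertion of runners goes back to James and Mathas \cite{JM}; see also \cite{CM,Qin}.

The paper is organized as follows. Section~\ref{SPrelim} fixes notation, and Section~\ref{SDouble} defines the cluster double. In Section~\ref{SKLR} we deform $R_{\rho,d}$ to an order in a semisimple algebra and compute certain elements in seminormal form. In Section~\ref{SMain} we show that the factors which link different clusters cancel, and we prove Theorem~\ref{TA}. Section~\ref{STwo} proves Theorem~\ref{TB} by comparing discriminants. In Section~\ref{SQuantum} we obtain Theorem~\ref{TC} by applying these results to two different clusterings of one larger abacus.

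\section{Preliminaries}\label{SPrelim}

\subsection{Ground rings}
For $m\in\Z$, let $[m]_q$ be the Laurent polynomial $(q^m-1)/(q-1)$. Throughout, $\cO$ is a ring with two elements $q,\hbar$, of one of the following kinds:
\begin{enumerate}
\item[(G)] $\cO=\Z[\hbar]$, with $q=1$ and $\deg\hbar=2$;
\item[(L)] $\cO$ is a complete discrete valuation ring with residue field $\F$, its maximal ideal contains $q-1$ and $\hbar$, and $\hbar[m]_q\ne0$ for $m\ne0$.
\end{enumerate}
Let $K$ be the fraction field of $\cO$. The elements $z_m:=\hbar[m]_q$ are distinct, and $z_{m+1}=qz_m+\hbar$. Given a modulus $a\ge1$, we write $\bar x\in[0,a-1]$ for the residue of $x\in\Z$ and put
\[
z(x):=z_{\lfloor x/a\rfloor},\qquad
\br{x,y}:=\begin{cases}z(x)-z(y)&\text{if }\bar x=\bar y,\\1&\text{otherwise.}\end{cases}
\]
The modulus is $a_k$ for contents in the $k$th cluster, which we denote by $c,c'$. In all other cases it is $e$.

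\subsection{Partitions and abaci}
Fix a \emph{charge} $\kappa\in\Z$. The node in row $i$ and column $j$ has \emph{content} $\kappa+j-i$. The \emph{beads} of a partition $\la$ are the integers $\la_i+\kappa-i$ for $i\ge1$, and the other integers are \emph{holes}. The position $me+i$ lies in row $m$ of runner $i$. Moving a bead from $x_0$ to a hole $x_1>x_0$ adds a rim hook with contents $(x_0,x_1]$. We have $\mu\subseteq\nu$ if and only if, for each $x$, the partition $\nu$ has at least as many beads in $[x,\infty)$ as $\mu$. For the core $\rho$, we take $b_i$ to be the row of the first hole on runner $i$.

Let $\al_i$, for $i\in\Z/e\Z$, be the simple roots of type $A^{(1)}_{e-1}$, let $Q_+$ be their non-negative span, and let $\de=\sum_i\al_i$. For a skew shape $X$, let $\cont(X)\in Q_+$ be the sum of $\al_{\bar x}$ over the contents $x$ of its nodes. We write $\Par_{\rho,d}$ for the set of partitions with core $\rho$ and weight $d$, and $\Par^m(d)$ for the set of $m$-multipartitions of $d$.

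\subsection{Clusters}
Fix a $d$-clustering of $\rho$, with charge $\kappa$. Put $g_k=a_0+\dots+a_{k-1}$. The map
\[
\pi_k(ma_k+i)=me+g_k+i\qquad(m\in\Z,\ 0\le i<a_k)
\]
enumerates the positions of cluster $k$, and it preserves $z$ and $\br{\cdot,\cdot}$. Pulling back the beads of a partition $\la$ along $\pi_k$ gives a partition $\la^k$, the $k$th \emph{component} of $\la$. For $\la\in\Par_{\rho,d}$, its charge $\kappa_k$ does not depend on $\la$. This identifies $\Par_{\rho,d}$ with the set of tuples $(\la^0,\dots,\la^\ell)$ in which $\la^k$ has $a_k$-core $\rho^k$ and the weights add up to $d$.

\begin{Lemma}\label{LScopes}
For each $d$, all but finitely many blocks of weight $d$ of the algebras $H_N(\bar v)$ are Morita equivalent to a block whose core has a $d$-clustering.
\end{Lemma}

\begin{proof}
Arrange the numbers $p_i=eb_i+i$ in increasing order. Only finitely many cores have all consecutive differences at most $(d-1)e$. For any other core, the runners can be divided into non-empty sets of low and high runners, so that $p_{i'}-p_i>(d-1)e$ for $i$ low and $i'$ high. If $i$ is high and $i+1\le e-1$ is low, then $b_i-b_{i+1}\ge d$, so interchanging these runners preserves the Morita class \cite{Sc,Jo}. It also preserves the inequalities. After finitely many interchanges the low runners come first, and then \eqref{EGap} holds.
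\end{proof}

\section{Cluster doubles}\label{SDouble}

\subsection{Colored tableaux}
A node of content $c$ in component $k$ is called \emph{affine} if $a_k\mid c$. Let $\mathsf Q$ be the abelian group generated by symbols $\al_{k,i}$, for $0\le k\le\ell$ and $i\in\Z/a_k\Z$, subject to the relations that $\de:=\sum_i\al_{k,i}$ is independent of $k$. The \emph{label} of a set of nodes is the sum of the corresponding $\al_{k,\bar c}$ in $\mathsf Q$.

The elements $j\in[1,\ell]$ are called \emph{colors}. A \emph{$j$-bend} is a skew multipartition whose components $k<j$ are horizontal strips, whose components $k\ge j$ are vertical strips, and whose affine nodes all lie in components $j-1$ and $j$.

A \emph{type} is a finite sequence $\bb=((\be_1,j_1),(\be_2,j_2),\dots)$ of labels, possibly zero, and colors $j_1\le j_2\le\cdots$. A \emph{tableau} of type $\bb$ and shape $\la\in\Par_{\rho,d}$ is a chain of multipartitions from the empty one to $(\la^0,\dots,\la^\ell)$ whose $p$th step is a $j_p$-bend with label $\be_p$. Let $V(\bb)$ be the $K$-vector space with basis the tableaux of type $\bb$ and of all shapes in $\Par_{\rho,d}$.

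\subsection{Generators}\label{SSGen}
We define three kinds of shape-preserving maps between the spaces $V(\bb)$.

\emph{Splits and merges.} Let $\bb'$ be obtained from $\bb$ by replacing a term $(\be+\ga,j)$ with $(\be,j),(\ga,j)$. Suppose that a tableau $T'$ of type $\bb'$ is obtained from a tableau $T$ of type $\bb$ by cutting this step into bends $X,Y$. The split $V(\bb)\to V(\bb')$ and the merge $V(\bb')\to V(\bb)$ have matrix entries
\[
\prod_{u\in X,\,u'\in Y}\mathsf s(u,u')\qquad\text{and}\qquad\prod_{u\in X,\,u'\in Y}\mathsf m(u,u')
\]
between $T$ and $T'$, and all their other entries are zero. If $u,u'$ have contents $c,c'$, the factors are as follows.
\[
\begin{array}{l|c|c}
&\mathsf s(u,u')&\mathsf m(u,u')\\\hline
u,u'\text{ in one component }k<j&1&\br{c',c-1}/\br{c',c}\\
u,u'\text{ in one component }k\ge j&\br{c'-1,c}&1/\br{c',c}\\
u,u'\text{ affine, in components }j-1,j\text{ respectively}&1&q^{-1}\\
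\text{otherwise}&1&1
\end{array}
\]

\emph{Recolorings.} Suppose that two types differ in one term, which is $(\be,j)$ in the first and $(\be,j+1)$ in the second. The maps in both directions kill every chain which is not a tableau of both types. Lowering the color fixes the remaining chains. Raising the color multiplies such a chain by $\prod_{c,c'}\br{c'-1,c}$, where $c$ and $c'$ run independently over the contents in component $j$ of the bend.

\emph{Dots.} Fix a step $X$, let $\eta$ be an indeterminate, and put
\[
A_{k,i}=\prod_{c\equiv i}(1-\eta z(c)),\qquad A^-_{k,i}=\prod_{c-1\equiv i}(1-\eta z(c-1)),
\]
where $c$ runs over the contents in component $k$ of $X$. The dots on this step are the diagonal operators given by polynomials over $\cO$ in the coefficients of the power series
\begin{equation}\label{EDots}
\prod_kA_{k,0}\qquad\text{and}\qquad A_{k,i}/A^-_{k,i}.
\end{equation}

Let $D(\bb',\bb)$ be the $\cO$-span of all composites $V(\bb)\to V(\bb')$ of these maps. The \emph{cluster double} is
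\[
D=D(n,d):=\bigoplus_{\bb,\bb'}D(\bb',\bb),
\]
where $\bb,\bb'$ run over the types with $n$ terms of each color. In case (G), we put $D(n,d)_\Z:=D/\hbar D$. The degrees of the generators are given in \eqref{EDeg}.

\begin{Remark}\label{RCharge}
In case (G), the algebra $D$ is unchanged when $\kappa_k$ is replaced by $\kappa_k-a_k$. Indeed, the brackets do not change, and the first series in \eqref{EDots} is divided by $\prod_iA_{k,i}/A^-_{k,i}$. The series $A_{k,i}/A^-_{k,i}$ undergoes the substitution $\eta\mapsto\eta/(1+\hbar\eta)$ and is multiplied by a power of $1+\hbar\eta$ which is determined by the label.
\end{Remark}

\section{KLR algebras}\label{SKLR}

\subsection{Seminormal forms}
For distinct $i,j\in\Z/e\Z$, put
\[
P_{ij}(y,y')=\begin{cases}y'-y&\text{if }j=i+1\ne0,\\q^{-1}(y'-\hbar)-y&\text{if }j=i+1=0,\\1&\text{otherwise,}\end{cases}
\qquad Q_{ij}(y,y')=P_{ij}(y,y')P_{ji}(y',y).
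\]
Then $P_{\bar x\bar y}(z(x),z(y))=\br{y-1,x}$. For $\theta\in Q_+$, let $\hat R_\theta$ be the KLR algebra over $\cO$ for these polynomials \cite{KL,R}. It has generators $1_\bi,y_r,\psi_r$, and we use the signs of \cite{KK}. Thus $(\psi_ry_{r+1}-y_r\psi_r)1_\bi=\de_{i_r,i_{r+1}}1_\bi$ and $\psi_r^21_\bi=Q_{i_ri_{r+1}}(y_r,y_{r+1})1_\bi$, with $Q_{ii}=0$. Let $R_\theta$ be the quotient by the elements $(y_1-z(\kappa))^{\de_{i_1,\bar\kappa}}1_\bi$, and let $R:=R_{\cont(\rho)+d\de}$. Setting $q=1$ and $\hbar=0$ and rotating the quiver gives the relations of $R_{\rho,d}$.

We use three known facts. The $\cO$-module $R_\theta$ is finitely generated and projective; this follows from \cite[Theorem 4.5, Remark 4.20]{KK}, applied over $\Z[q^{\pm1},\hbar]$. Its rank is the number of pairs of standard tableaux of a common shape $\la$ with $\cont(\la)=\theta$ \cite[Theorem 4.20]{BK2}. Over any field, $R_{\rho,d}$ has $|\Par^{e-1}(d)|$ simple modules; see \cite[Theorem 6.2]{KK} and \cite[\S5.3]{EK2}.

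Identify a standard tableau with its content sequence $\mathbf x=(x_1,x_2,\dots)$. Let $S^\la$ be the space of $K$-valued functions on the standard tableaux of shape $\la$, extended by zero to other sequences. Let $1_\bi$ be the projection onto the tableaux with residue sequence $\bi$, let $y_r$ be multiplication by $z(x_r)$, and put
\begin{equation}\label{ESemi}
(\psi_rf)(\mathbf x)=\begin{cases}\big(f(s_r\mathbf x)-f(\mathbf x)\big)/\br{x_r,x_{r+1}}&\text{if }\bar x_r=\bar x_{r+1},\\
\br{x_{r+1}-1,x_r}\,f(s_r\mathbf x)&\text{otherwise.}\end{cases}
\end{equation}

\begin{Lemma}[cf.\ \cite{HM,EM}]\label{LSemi}
These formulas define an isomorphism from $R_\theta\otimes K$ to $\prod_{\cont(\la)=\theta}\End_K(S^\la)$.
\end{Lemma}

\begin{proof}
The cyclotomic relation and the commutation of distant generators are clear. Every other relation involves at most three consecutive entries, and these have distinct contents. On functions on all orderings of these contents, the formulas are an evaluation of the polynomial representation \cite[\S3.2]{R}, so the relation holds there. For each $x$, the functions which vanish whenever $x$ precedes $x+1$ form a submodule. Hence the standard orderings give a subquotient, and the relation holds in $S^\la$.

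The $1_\bi$ and $y_r$ separate all standard tableaux. The coefficient of $f(s_r\mathbf x)$ in \eqref{ESemi} is non-zero when both sequences are standard. So the $S^\la$ are absolutely irreducible and pairwise non-isomorphic. Now compare dimensions.
\end{proof}

\subsection{Thick strands}\label{SSThick}
A divided power word $\bi=(i_1^{(m_1)},i_2^{(m_2)},\dots)$ has an idempotent $1_\bi$. It is the product of the nil-Hecke idempotents $\psi_{w_0}y_2y_3^2\cdots y_m^{m-1}$ of its segments. By \eqref{ESemi}, the space $1_\bi S^\la$ consists of the functions which are symmetric in each segment. Characteristic functions give it a basis indexed by the \emph{$\bi$-tableaux}, that is, by the chains of partitions whose $p$th step adds $m_p$ nodes of residue $i_p$.

For $\be=\sum_i\be_i\al_i\in Q_+$ and a color $j$, let $\bl^j(\be)$ be the divided power word with letters $i^{(\be_i)}$ in the order
\[
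0,1,\dots,g_j-1,\ e-1,e-2,\dots,g_j.
\]
In this order $i$ precedes $i+1\in\Z/e\Z$ exactly when $i<g_j$. Let $w$ be the shortest permutation taking $\bl^j(\be+\ga)$ to $\bl^j(\be)\bl^j(\ga)$. The \emph{KLR split} is $\psi_w$. The \emph{KLR merge} is $\psi_{w^{-1}}$ followed, for each $i$, by the crossing of the first $\be_i$ strands of residue $i$ over the last $\ga_i$. The \emph{KLR recolorings} are given by the shortest permutations between $\bl^j(\be)$ and $\bl^{j+1}(\be)$.

\begin{Lemma}\label{LEntries}
Applied within any divided power word, these elements map the corresponding spaces $1_\bi S^\la$ to one another. A matrix entry can be non-zero only if one chain refines the other (for a split or merge) or the two chains agree outside the recolored subword. Let $X,Y$ be the sets of contents added by the subwords of weights $\be,\ga$. The entries of the split and the merge are
\begin{equation}\label{EEntries}
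\prod_{\substack{x\in X,\,y\in Y\\\bar x\ge g_j}}\br{y-1,x}
\qquad\text{and}\qquad
\pm\prod_{\substack{x\in X,\,y\in Y\\\bar y<g_j}}\br{y,x-1}\Big/\prod_{x\in X,\,y\in Y}\br{y,x},
\end{equation}
with a sign depending only on $\be,\ga,j$. Lowering the color has entries $1$. Raising it has entries $\prod\br{y-1,x}$, taken over $x,y\in X$ with $g_j\le\bar x<g_{j+1}$.
\end{Lemma}

\begin{proof}
If a permutation takes one standard tableau to another, then all intermediate tableaux along a reduced expression are standard. So a reduced product of crossings of distinct residues contributes $\br{y-1,x}$ for each crossed pair which ends with $x$ before $y$. This gives the formulas for splits and recolorings, and the numerator for merges. On functions symmetric in two adjacent segments of residue $i$, the crossing of the segments is the divided difference operator $f\mapsto\sum_{X_i,Y_i}f(X_i,Y_i)/\prod\br{y,x}$. This gives the denominator. All the resulting functions are symmetric in each segment.
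\end{proof}

Consider sequences $\bb=(\be_p,j_p)_p$ and $\bb'=(\be'_r,j'_r)_r$ with weakly increasing colors and with entries in $Q_+$ adding up to $\theta$. Let $\bl(\bb)$ be the concatenation of the words $\bl^{j_p}(\be_p)$. Choose elements $\be_{rp}\in Q_+$ with $\sum_r\be_{rp}=\be_p$ and $\sum_p\be_{rp}=\be'_r$. A \emph{standard element} is a composite of the following four stages.
\begin{enumerate}
\item Split each $\be_p$ into the \emph{pieces} $\be_{1p},\be_{2p},\dots$.
\item Multiply by a polynomial which is symmetric in the strands of each residue in each piece.
\item Put the pieces in the lexicographic order of $(r,p)$, and give $\be_{rp}$ the color $j'_r$. To do this, insert $\ell-1$ dividers between the colors and follow a reduced expression for the permutation of pieces and dividers. A piece passes a divider by a recoloring. Two pieces pass each other by a \emph{crossing}, meaning a merge followed by a split.
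\item Merge $\be_{r1},\be_{r2},\dots$ for each $r$.
\end{enumerate}

\begin{Lemma}[cf.\ \cite{SW}]\label{LSpan}
The elements $1_{\bl(\bb')}\,x\,1_{\bl(\bb)}$, for $x$ standard, span $1_{\bl(\bb')}\hat R_\theta1_{\bl(\bb)}$.
\end{Lemma}

\begin{proof}
Filter $\hat R_\theta$ by the number of crossings of strands with distinct residues. The rewriting which expresses a diagram in the usual basis never increases this number. Two reduced expressions of a permutation give the same element modulo lower terms.

Let $W,W'$ be the Young subgroups of the segments of $\bl(\bb),\bl(\bb')$, and let $w'$ be the longest element of $W'$. We have $1_{\bl(\bb')}\hat R_\theta\subseteq\psi_{w'}\hat R_\theta$. Also $\psi_{w'}\psi_r=0$ for $s_r\in W'$, and $\psi_r1_{\bl(\bb)}=0$ for $s_r\in W$. Hence each filtration step of our module is spanned by elements $\psi_{w'}\psi_wf1_{\bl(\bb)}$, where $w$ is a minimal double coset representative and $f$ is a polynomial.

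Let $\be_{rp}$ be the weight of the strands which $w$ takes from subword $p$ to subword $r$, and let $w''$ be the longest element of $W''=W\cap w^{-1}W'w$. Modulo lower terms,
\[
\psi_{w'}\psi_wf1_{\bl(\bb)}\equiv\psi_{w'ww''}\psi_{w''}f1_{\bl(\bb)}=\psi_{w'ww''}f'1_{\bl(\bb)},
\]
where the divided difference $f'$ of $f$ is $W''$-invariant.

The standard element for $(\be_{rp})$ has underlying permutation $w'ww''$, and its diagram is reduced. Indeed, two strands in different pieces cross at most once: in stage (1) if the pieces have the same $p$, in stage (4) if they have the same $r$, and in stage (3) otherwise. Two strands in one piece cross at most once, since its color changes monotonically. Finally, $f'$ passes through the splits without error terms. The lemma follows by induction on the filtration.
\end{proof}

\subsection{An integral trace}
For a partition $\la$, put $h_\la:=\prod\br{y,x}$, where the product is over the pairs of a hole $x$ and a bead $y>x$. Let $\chi^\la$ be the character of $S^\la$. The following construction is modeled on the symmetrizing form of \cite{SVV}.

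\begin{Lemma}\label{LTrace}
There are elements $\varsigma_\la\in h_\la^{-1}\cO^\times$ such that $\tau:=\sum_\la\varsigma_\la\chi^\la$ maps every $R_\theta$ into $\cO$.
\end{Lemma}

\begin{proof}
Put $F_{ii}(y,y')=(y-y')^2$ and $F_{ij}=Q_{ij}^{-1}$ for $i\ne j$. For a partition $\mu$, let
\[
\phi_{\mu,i}(y)=(y-z(\kappa))^{-\de_{i,\bar\kappa}}\prod_xF_{i\bar x}(y,z(x)),
\]
where $x$ runs over the contents of the nodes of $\mu$. Up to a unit, this telescopes to $\prod_{\rm rem}(y-z(x))/\prod_{\rm add}(y-z(x))$, with products over the removable and the addable $i$-nodes. Set $\varsigma_\varnothing=1$. If $\la$ is obtained from $\mu$ by adding a node of content $x$, set
\[
\varsigma_\la=\varsigma_\mu\operatorname{Res}_{y=z(x)}\phi_{\mu,\bar x}(y).
\]
This is consistent, because $F_{ij}(y,y')=F_{ji}(y',y)$. Inspecting the two runners affected by the move from $x-1$ to $x$ shows that the residue is a unit multiple of $h_\mu/h_\la$.

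Let $R(m)$ be the sum of the $R_\theta$ with $m$ strands. We show by induction that $\tau(R(m))\subseteq\cO$. Let $\varepsilon_i$ be the sum of the $1_\bi$ with $i_m=i$. Modulo commutators, $R(m)$ is spanned by the elements $ay_m^r\varepsilon_i$ and $a\psi_{m-1}\varepsilon_i$ with $a\in R(m-1)$. The off-diagonal entries of $\psi_{m-1}$ change the shape of the first $m-1$ nodes, so they do not contribute to the trace. The value of $\tau$ is therefore
\[
\sum_\mu\varsigma_\mu\sum_{\mathbf x}a_{\mathbf x\mathbf x}\sum_x\operatorname{Res}_{y=z(x)}\phi_{\mu,i}(y)g(y).
\]
Here $\mathbf x$ runs over the standard tableaux of shape $\mu$, and $x$ runs over the contents of the addable $i$-nodes. The function $g$ is $y^r$ in the first case and $\de_{\bar x_{m-1},i}/(y-z(x_{m-1}))$ in the second. Since $\phi_{\mu,i}$ vanishes at the removable $i$-nodes, the inner sum includes all finite poles. So it is the coefficient of $y^{-1}$ in the expansion at infinity. For each residue sequence, this coefficient is a polynomial over $\cO$ in $z(x_1),\dots,z(x_{m-1})$. Hence the value is $\tau(aa')$ for some $a'\in R(m-1)$.
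\end{proof}

\section{Blocks and cluster doubles}\label{SMain}

\subsection{Intermediate partitions}
Let $\si$ be the $e$-core whose components are empty and have charges $\kappa_k$. Adding a node $u$ of content $c$ to component $k$ adds a rim hook with contents
\[
N(u):=(\pi_k(c-1),\pi_k(c)].
\]
If $u$ is not affine, then $N(u)=\{\pi_k(c)\}$. If $c=ma_k$, then $N(u)$ consists of $\pi_k(c)$, row $m$ of all earlier clusters, and row $m-1$ of all later clusters.

Put $\varphi_j(\be)=\be_0-\be_{g_j}$, and call an element $\be$ of the root lattice \emph{balanced} if $\varphi_j(\be)=0$ for every color $j$. The assignment $u\mapsto\sum_{x\in N(u)}\al_{\bar x}$ induces a surjection from $\mathsf Q$ to the group of balanced elements. Both groups are free of rank $e-\ell$, so this is an isomorphism. From now on we regard labels as elements of $Q_+$.

\begin{Lemma}\label{LSep}
Let $\la\in\Par_{\rho,d}$ and $\si\subseteq\mu\subseteq\la$.
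\begin{enumerate}
\item[(i)] We have $\varphi_j(\cont(\mu\setminus\si))\ge0$ for every $j$.
\item[(ii)] Taking components is an isomorphism from the poset of those $\mu$ for which $\cont(\mu\setminus\si)$ is balanced to the poset of multipartitions contained in $(\la^k)_k$.
\item[(iii)] Let $\mu\subseteq\nu$ lie in this poset, and put $\be=\cont(\nu\setminus\mu)$. Then $\nu\setminus\mu$ has an $\bl^j(\be)$-tableau if and only if $(\nu^k\setminus\mu^k)_k$ is a $j$-bend. Such a tableau is unique.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $H_k$ be the first hole and $B_k$ the last bead of $\la$ in cluster $k$. Let $k<l$, and suppose that $B_k,H_l$ lie on runners $i,i'$, which carry weights $t,t'$. Then $t+t'\le d$. The row of $B_k$ is at most $b_i-1+t$, and the row of $H_l$ is at least $b_{i'}-t'$. So $B_k<H_l$ by \eqref{EGap}.

Thus the intervals $W_k=[H_k,B_k]$ are disjoint. In $W_k$, both $\la$ and $\si$ have beads at all positions of later clusters and holes at all positions of earlier clusters. All contents of $\la\setminus\si$ lie in the sets $(H_k,B_k]$. So the display of $\mu$ is obtained from that of $\si$ by rearranging the beads within each $W_k$.

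The number $\varphi_j(\cont(\mu\setminus\si))$ is the net number of beads moved into the clusters before cluster $j$. For $k\ge j$, these clusters start out empty in $W_k$. For $k<j$, the remaining clusters start out full in $W_k$. So every $W_k$ makes a non-negative contribution, which proves (i). All contributions vanish exactly when, for each $k$, only positions of cluster $k$ change in $W_k$. This proves (ii).

An $\bl^j(\be)$-tableau is determined by its shape. It exists if and only if adjacent nodes of contents $x,x+1$ lie in one row when $\bar x<g_j$, and in one column when $\bar x\ge g_j$. This excludes $2\times2$ squares, hence repeated contents. If no content repeats and both $x$ and $x+1$ occur, then these two nodes lie in one row exactly when $x$ is a hole of $\mu$.

There are two kinds of such positions $x$. The first kind are the positions $\pi_k(c)$ for which $c$ and $c+1$ occur in $\nu^k\setminus\mu^k$. The conditions for these say that $\nu^k\setminus\mu^k$ is a horizontal strip for $k<j$ and a vertical strip for $k\ge j$. The second kind are the positions of other clusters in $N(u)$, for an affine node $u$ of a component $k$. They are holes in the earlier clusters and beads in the later ones. The conditions for these say that $k\in\{j-1,j\}$.
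\end{proof}

\subsection{An isomorphism}
Removing all removable nodes of one residue from a core leaves a core. Iterating this gives a divided power word $\bi_\si$ for which $\si$ has exactly one tableau. Let $\theta=\cont(\rho)+d\de-\cont(\si)$. For a type $\bb$ whose labels add up to $\theta$, define the \emph{Gelfand--Graev idempotent}
\[
\ga^\bb:=1_{\bi_\si\,\bl(\bb)}\in R.
\]
Lemma~\ref{LSep} identifies $\bigoplus_{\la\in\Par_{\rho,d}}\ga^\bb S^\la$ with $V(\bb)$.

\begin{Proposition}\label{PIso}
After a rescaling of the tableaux, the action on the modules $S^\la$ gives isomorphisms $\ga^{\bb'}R\ga^\bb\to D(\bb',\bb)$ which are compatible with multiplication. The module $D(\bb',\bb)$ is spanned by the composites described in \S\ref{SSThick}, formed from the maps of \S\ref{SSGen}.
\end{Proposition}

\begin{proof}
The action is faithful by Lemma~\ref{LSemi}.

\emph{Step 1: removing the core.} Consider the Mackey decomposition of $\ga^{\bb'}R\ga^\bb$ with respect to $\hat R_{\cont(\si)}\otimes\hat R_\theta$ \cite[Proposition 2.18]{KL}. A non-trivial double coset can contribute only if $\cont(\si)-\ga$ and $\cont(\si)+\ga$ are both contents of partitions, for some $0\ne\ga\in Q_+$. A partition $\mu$ with $\cont(\mu)=\be$ has weight $(\Lambda_{\bar\kappa},\be)-(\be,\be)/2$. So the two weights add up to $-(\ga,\ga)$. This forces $\ga=m\de$ with $m>0$, and then the first weight is $-m$, which is impossible.

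The algebra $1_{\bi_\si}R_{\cont(\si)}1_{\bi_\si}$ is projective of rank one, so it equals $\cO$. Therefore $\ga^{\bb'}R\ga^\bb$ is the image of $1_{\bl(\bb')}\hat R_\theta1_{\bl(\bb)}$, and it is spanned by standard elements.

\emph{Step 2: the pieces are balanced.} Suppose that a standard element acts non-trivially on some $\ga^\bb S^\la$. Lemma~\ref{LSep}(i), applied after stage (1), gives $\varphi_j(\be_{1p}+\dots+\be_{rp})\ge0$ for all $j,r,p$. The sum of these numbers over $p$ is $\varphi_j(\be'_1+\dots+\be'_r)=0$. So all pieces are balanced, and they are labels by Lemma~\ref{LSep}(ii). It remains to match the KLR generators with the maps of \S\ref{SSGen}.

\emph{Step 3: dots and recolorings.} For a bend $X$, let $E_i=\prod_{x\equiv i}(1-\eta z(x))$ and $E_i^-=\prod_{x-1\equiv i}(1-\eta z(x-1))$, where $x$ runs over $\bigsqcup_{u\in X}N(u)$. The coefficients of the $E_i$ generate the symmetric polynomials of stage (2), and the coefficients of the $E_i^-$ are among these polynomials. Moreover,
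\[
E_0=\prod_kA_{k,0},\qquad E_{g_k+i}/E^-_{g_k+i}=A_{k,i}/A^-_{k,i},\qquad E_i^-=E_{i+1}\quad(i\le e-2).
\]
So the symmetric polynomials are exactly the dots.

Now let $X$ be both a $j$-bend and a $(j+1)$-bend. Its affine nodes lie in component $j$. So, for $u\in X$, the sets $N(u)$ and $N(u)-1$ meet cluster $j$ only if $u$ lies in component $j$. They then meet it at $\pi_j(c)$ and $\pi_j(c-1)$. By Lemma~\ref{LEntries}, the KLR recolorings have the required entries.

\emph{Step 4: the product of a split entry and a merge entry.} Let $u,u'$ be distinct nodes of a $j$-bend, in components $k,l$. The sets $N(u)=(x_0,x_1]$ and $N(u')=(y_0,y_1]$ are disjoint. Ignoring the global sign, their contribution to the product of the two expressions in \eqref{EEntries} telescopes to
\[
\zeta(u,u')=\prod_{y\in N(u'),\ \bar y<g_j}\frac{\br{y,x_0}}{\br{y,x_1}}\ \prod_{x\in N(u),\ \bar x\ge g_j}\frac{\br{y_0,x}}{\br{y_1,x}}.
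\]
Only positions $y$ in cluster $k$ contribute to the first product, and only if $k<j$. Only positions $x$ in cluster $l$ contribute to the second, and only if $l\ge j$.

If $k=l$, we obtain $\br{c',c-1}/\br{c',c}$ for $k<j$ and $\br{c'-1,c}/\br{c',c}$ for $k\ge j$. Let $k\ne l$. Then $N(u')$ meets cluster $k$ only if $u'$ is affine, and it does so in a full row. Also $z(x_0)=z(x_1)$ unless $u$ is affine. So the first product is $1$ unless both nodes are affine, and the same holds for the second. This leaves only the case $k=j-1$, $l=j$, $c=ma_k$, $c'=m'a_l$, in which
\[
\zeta(u,u')=\frac{z_{m'}-z_{m-1}}{z_{m'}-z_m}\cdot\frac{z_{m'-1}-z_{m-1}}{z_{m'}-z_{m-1}}=q^{-1}.
\]
In every case, $\zeta(u,u')=\mathsf s(u,u')\mathsf m(u,u')$.

\emph{Step 5: rescaling.} For nodes $u,u'$, let $G_l(u,u')$ be the product of $\br{y-1,x}$ over $y\in N(u')$ and over the $x\in N(u)$ which lie in cluster $l$. The pair contributes $\prod_{l\ge j}G_l(u,u')$ to the KLR split of color $j$. If both nodes lie in component $l\ge j$, then $G_l(u,u')=\mathsf s(u,u')$. Let $G(u,u')$ be the product of the remaining factors with $l\ge j$.

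Call $j$ \emph{possible} if neither node is an affine node outside components $j-1,j$. The possible colors form an interval. If $j$ and $j+1$ are both possible, then $G_j(u,u')=1$ unless both nodes lie in component $j$, as in Step 3. Hence $G(u,u')$ is the same for all possible $j$. Put $G(u,u')=1$ if no color is possible, and replace any zero value by $1$. A zero value never occurs in a split of a bend, because for $\bar x\ge g_j$ the node of content $x+1$ must be added before that of content $x$.

Multiply each tableau by $\prod G(u,u')$, taken over the pairs for which $u$ is added at an earlier step than $u'$. This does not affect dots or recolorings. The split entries become $\prod\mathsf s(u,u')$. By Step 4, the merge entries become $\pm\prod\mathsf m(u,u')$.
\end{proof}

In case (G), we grade $D$ by means of this isomorphism. As in \cite[\S8.3]{EK2}, each $R\ga^\bb$ is shifted by $-\sum\binom m2$, where $m$ runs over the exponents of $\bl(\bb)$. A coefficient of $\eta^m$ in \eqref{EDots} then has degree $2m$. The splits and merges, and the recolorings, have respective degrees
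\begin{equation}\label{EDeg}
\sum_{i<g_j}\ga_i\be_{i+1}+\sum_{i\ge g_j}\be_i\ga_{i+1}-\sum_i\be_i\ga_i
\qquad\text{and}\qquad
\sum_{g_j\le i<g_{j+1}}\be_i\be_{i+1}.
\end{equation}

\subsection{Morita equivalences}

\begin{Theorem}\label{TMorita}
If $n\ge\sum_k|\rho^k|+d\max_ka_k$, then the $\cO$-algebras $R$ and $D(n,d)$ are Morita equivalent. In case (G), the equivalence is graded.
\end{Theorem}

\begin{proof}
A tableau has at most $n$ non-empty steps. So every non-zero $\ga^\bb$ comes from a type with $n$ terms of each color. By Proposition~\ref{PIso}, it suffices to show that the $\ga^\bb$ generate the unit ideal. By Nakayama's lemma, this can be checked over fields $\Bbbk$ in which $q=1$ and $\hbar=0$.

Let $\mathsf F$ be the tensor product of $\ell+1$ copies of the algebra of symmetric functions over $\Q$. Let $P_\bb\in\mathsf F$ be the sum of $s_{\la^0}\otimes\dots\otimes s_{\la^\ell}$ over all tableaux of type $\bb$, where $\la$ is the shape. The numbers $\dim\ga^{\bb'}R_\Bbbk\ga^\bb$ form the Gram matrix of the $P_\bb$. So the number of isomorphism classes of indecomposable summands of the modules $R_\Bbbk\ga^\bb$ is at least the dimension of the span of the $P_\bb$. It remains to show that this dimension is at least $|\Par^{e-1}(d)|$.

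The $k$th factor of $\mathsf F$ is $\mathsf V_k\otimes\mathsf H_k$, where $\mathsf V_k=\Q[p_m\mid a_k\nmid m]$ and $\mathsf H_k=\Q[p_{a_km}\mid m\ge1]$ are generated by power sums. For $a_k\ge2$, the operators $f_{k,i}$ which add a node of residue $i$ commute with $\mathsf H_k$. They generate $\mathsf V_k$ from $1$, and $\mathsf V_k$ is the basic module. Its weight space for a core and a weight $t$ has dimension $|\Par^{a_k-1}(t)|$; see \cite[Section 4]{LLT}. Write $\mathsf V=\bigotimes_k\mathsf V_k$ and $\mathsf H=\bigotimes_k\mathsf H_k$, and give $p_{a_km}\in\mathsf H_k$ degree $m$.

Let $B_{j,m}$ be the operator which adds all $j$-bends with label $m\de$. It is the part of multiplication by
\[
\sum_{t=0}^mh_{a_{j-1}t}\otimes e_{a_j(m-t)}
\]
in the factors $j-1,j$ which preserves the cores; here $h$ and $e$ denote the complete and elementary symmetric functions. Weight spaces with a non-empty core lie in the kernel of the algebra map $\mathsf F\to\mathsf H$ which kills the generators of $\mathsf V$. The image of the displayed element in $\mathsf H$ has linear part a combination, with non-zero coefficients, of $p_{a_{j-1}m}\in\mathsf H_{j-1}$ and $p_{a_jm}\in\mathsf H_j$. So these images are algebraically independent.

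Consequently, the ordered monomials $B$ of degree $t$ in the $B_{j,m}$ satisfy $B\cdot1=1\otimes\bar B$ modulo terms of smaller $\mathsf H$-degree, and the $|\Par^\ell(t)|$ elements $\bar B$ are linearly independent. For a monomial $f$ in the $f_{k,i}$, the leading term of $fB\cdot1$ is $(f\cdot1)\otimes\bar B$. Since $\ell+\sum_k(a_k-1)=e-1$, the vectors $fB\cdot1$ with cores $\rho^k$ and total weight $d$ span a space of dimension at least $|\Par^{e-1}(d)|$.

Each of these vectors is some $P_\bb$. Indeed, for $j=1,\dots,\ell$ in turn, use color $j$ to apply first the $B_{j,m}$ and then the $f_{j-1,i}$. At the end, use color $\ell$ to apply the $f_{\ell,i}$.
\end{proof}

Reducing case (G) modulo $\hbar$ proves Theorem~\ref{TA}.

\begin{Remark}\label{RRoCK}
Let all $a_k$ be $1$. Then $\si=\rho$, labels are multiples of $\de$, and the $\ga^\bb$ are the Gelfand--Graev idempotents of \cite[\S6.1]{EK2} with increasing colors. By Proposition~\ref{PIso}, the algebra $D(n,d)_\Z$ is a truncation of the algebra $E(n(e-1),d)$ of \cite[\S8.3]{EK2}. For $n\ge d$, that algebra is identified there with $D_Q(n(e-1),d)$. The truncation keeps $n$ indices of each color, so it is $D_Q(n,d)$.
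\end{Remark}

\begin{Remark}\label{RSharp}
Let $e=d=2$, $\rho=\varnothing$ and $\kappa=0$, so that $b_1-b_0=d-2$. By Remarks~\ref{RCharge} and~\ref{RRoCK}, the construction of Section~\ref{SDouble} gives a Turner double. Over $\mathbb C$ its Cartan matrix is $\left(\begin{smallmatrix}3&1\\1&3\end{smallmatrix}\right)$, whereas that of the block $H_4(-1)$ is $\left(\begin{smallmatrix}4&2\\2&3\end{smallmatrix}\right)$.
\end{Remark}

\section{Two clusters and Schur algebras}\label{STwo}

In this section $\ell=1$, the integer $n$ is as in Theorem~\ref{TMorita}, and $\cO$ is of kind (L). For $k=0,1$, we assume that there is $v_k\in\cO$ with $v_k^{a_k}=q$. If $a_k\ge2$, we also assume that the image of $v_k$ in $\F$ has quantum characteristic $a_k$, and that $[a_k]_{v_k}\in\hbar\cO^\times$.

Multiply each tableau by the non-zero brackets $\br{c'-1,c}$, taken over the pairs of nodes $u,u'$ of component $1$ for which $u$ is added at an earlier step than $u'$. After this rescaling all split entries are $1$. The factors of a merge entry become
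\begin{equation}\label{EKernel}
\frac{\br{c',c-1}}{\br{c',c}},\qquad\frac{\br{c'-1,c}}{\br{c',c}},\qquad q^{-1}\text{ or }1,\qquad1,
\end{equation}
for $u,u'$ in components $(0,0)$, $(1,1)$, $(0,1)$, $(1,0)$ respectively. The value $q^{-1}$ occurs when both nodes are affine.

\subsection{A single cluster}\label{SSSingle}
Let $\cS_k$ be the $\cO$-linear category defined as in \S\ref{SSGen} for component $k$ alone. Its objects are sequences of residue vectors, that is, of non-negative combinations of the $\al_{k,i}$. Its morphisms are generated by splits, merges and the coefficients of all the polynomials $A_{k,i}$. An object is \emph{thin} if each step has at most one node. Let $S_k(t)$ be the sum of the morphism spaces between sequences of length $n$, for the shapes with core $\rho^k$ and weight $t$. Let $I_k(t)\subseteq S_k(t)$ be the ideal spanned by the morphisms which factor through a thin object. Put $S_k(t)^\vee=I_k(t)$ if $a_k\ge2$, and $S_k(t)^\vee=\hbar^tI_k(t)$ if $a_k=1$.

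We recall some facts about the Hecke algebra $H=H_m(v)$, where $v$ is generic or equals $v_k$; see \cite{Ma}. Let $x_\mu=\sum_{w\in\Si_\mu}T_w$, so that $S_v(n,m)=\End_H(\bigoplus_\mu x_\mu H)$. The homomorphisms between the modules $x_\mu H$ are generated by the inclusions, which we call \emph{Hecke splits}, and by the left multiplications by sums of $T_w$ over minimal coset representatives, which we call \emph{Hecke merges} \cite{DG}. Put
\[
\{c',c\}=[c']_v-[c]_v,\qquad\omega(c,c')=v\{c',c-1\}/\{c',c\}.
\]
The irreducible $H_K$-module $S^\la_v$ is the space of functions on standard tableaux, with
\[
((T_r+1)f)(\bc)=\omega(c_r,c_{r+1})f(\bc)+\omega(c_{r+1},c_r)f(s_r\bc).
\]
The weight space $x_\mu S^\la_v$ of the Weyl module therefore has a basis of characteristic functions of chains of horizontal strips. In this basis, Hecke splits have entries $1$, and Hecke merges have entries
\begin{equation}\label{EHL}
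\prod_{c\in X,\,c'\in Y}\omega(c,c').
\end{equation}
Indeed, on functions on all orderings of the contents of a horizontal strip, we have $\sum_wT_w=\sum_ww\circ\prod_{i<j}\omega(c_i,c_j)$; see \cite[\S5.5]{Mac}. Restriction to the standard orderings is a homomorphism, because $\omega(c+1,c)=0$.

\begin{Lemma}\label{LSchur}
Let $m=|\rho^k|+a_kt$ and $v=v_k$.
\begin{enumerate}
\item[(i)] $S_k(t)$ is the direct factor of $S_v(n,m)_\cO$ belonging to the core $\rho^0$ if $k=0$, and to the conjugate of $\rho^1$ if $k=1$. The shapes $\la^0$ and $\la^1$ correspond to the Weyl modules of highest weights $\la^0$ and $(\la^1)'$.
\item[(ii)] $S_k(t)^\vee$ is the dual lattice of $S_k(t)$ for a trace form in which the character of shape $\la^k$ has coefficient in $h_{\la^k}^{-1}\cO^\times$. In particular, $S_k(t)^\vee\cong S_k(t)^*$ as bimodules.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) For $k=1$ we transpose all shapes, and note that $\omega(-c,-c')=v\{c'-1,c\}/\{c',c\}$. In both cases, \eqref{EHL} is obtained from \eqref{EKernel} by replacing $\br{\cdot,\cdot}$ with $\{\cdot,\cdot\}$ and multiplying by a constant power of $v$. If $a_k=1$, this replacement changes nothing.

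Let $a_k\ge2$. Then $[c]_v=[\bar c]_v+v^{\bar c}\epsilon z(c)$, where $\epsilon=[a_k]_v/\hbar$ is a unit. So
\begin{equation}\label{EU}
\{c',c\}=U(c',c)\br{c',c},\qquad
U(c',c):=\begin{cases}\epsilon v^{\bar c}&\text{if }\bar c=\bar c',\\\{c',c\}&\text{otherwise.}\end{cases}
\end{equation}
For fixed residues, $U$ is a polynomial in $z(c),z(c')$ with values in $\cO^\times$. The inverse of a diagonal operator with unit entries is a polynomial in that operator. So the two kinds of merges differ by invertible dots of $\cS_k$. Thus $S_k(t)$ contains the image of the Schur algebra.

Conversely, on the finitely many contents which occur, the indicator of a residue class and the function $z(c)$ are polynomials over $\cO$ in the eigenvalue of a Jucys--Murphy element. This follows from the Chinese remainder theorem, together with the identity $[c]_v=-[-c]_v/(1+(v-1)[-c]_v)$ when $k=1$. Symmetric polynomials in the Jucys--Murphy elements of one step commute with $x_\mu$. So the dots, and the projections onto prescribed residue vectors, belong to the Schur algebra.

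(ii) Let $\tau_H(T_w)=\de_{w,1}$. This is a symmetrizing form on $H$, whose Schur elements are, up to powers of $v$, the products of $[h]_v$ over the hook lengths $h$. Use the same coefficients to define a trace on the Schur algebra.

A homomorphism $x_\mu H\to x_\nu H$ is determined by the image $g$ of $x_\mu$, which is an arbitrary element of $x_\nu H\cap Hx_\mu$. The homomorphisms $x_\nu H\to x_\mu H$ which factor through $H$ are the left multiplications by $x_\mu g'$ with $g'\in H$. The trace of the composite is $\tau_H(gg')$. The double coset basis shows that $x_\nu H\cap Hx_\mu$ is a direct summand of the module $H$ over the ground ring. So the functionals $g\mapsto\tau_H(gg')$ are exactly the integral ones, and $I_k(t)$ is the dual lattice.

If $a_k\ge2$, then $[h]_v$ is a unit unless $a_k\mid h$, and in that case it is a unit multiple of $z_{h/a_k}$. So the Schur element is a unit multiple of $h_{\la^k}$. If $a_k=1$, it is a unit multiple of $\hbar^{-t}h_{\la^k}$, and we divide the form by $\hbar^t$.
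\end{proof}

\subsection{The filtration}
Let $V_t(\bb)\subseteq V(\bb)$ be spanned by the tableaux for which $\la^0$ has weight $t$. It is a direct sum of \emph{sectors} $\bp=(\bp',\bp'')$. Here $\bp'=(\be'_r)_r$ and $\bp''=(\be''_r)_r$ record the residue vectors of the steps in components $0$ and $1$. Between two sectors, every generator of $D$ acts by an element of $\cS_0\otimes\cS_1$. So we have a jointly injective family of homomorphisms
\[
\Phi_t\colon D\to S_0(t)\otimes S_1(d-t)\qquad(0\le t\le d).
\]
Put $J_t=\bigcap_{t'<t}\ker\Phi_{t'}$ and $J'_t=\bigcap_{t'>t}\ker\Phi_{t'}$.

\begin{Lemma}\label{LSort}
We have $\Phi_t(J_t)\supseteq S_0(t)^\vee\otimes S_1(d-t)$ and $\Phi_t(J'_t)\supseteq S_0(t)\otimes S_1(d-t)^\vee$.
\end{Lemma}

\begin{proof}
Let $\bp,\bq$ be sectors of $V_t(\bb),V_t(\bb')$. Let $f\colon\bp'\to\bq'$ lie in $S_0(t)^\vee$, and let $g\colon\bp''\to\bq''$ lie in $S_1(d-t)$. Regard the concatenation $\bp'\bp''$ as a type. Call a step with label $\be'_r$ \emph{pure} if it lies in component $0$, and a step with label $\be''_r$ \emph{pure} if it lies in component $1$.

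On pure steps, each generator of $\cS_k$ is induced by a generator of $D$. So $f$ and $g$ lift to morphisms $\tilde f,\tilde g$ which act on the first and on the second half of the type. We may assume that $\tilde f$ kills all tableaux whose first half is not pure. If $a_0\ge2$, this is automatic, since a step with label $\al_{0,i}$ is pure. If $a_0=1$, insert on every step of the thin object the coefficient of $\eta$ in $A^-_{0,0}/A_{0,0}$. This is $\hbar q^{c-1}$ on a node of component $0$ and is zero on a node of component $1$. The extra factor $\prod q^{c-1}$ is a unit of the Hecke algebra and can be absorbed into $f$.

It follows that $\tilde f\tilde g$ vanishes on $V_{t'}(\bp'\bp'')$ for $t'<t$. On $V_t(\bp'\bp'')$ it acts as $f\otimes g$ on the sector where all steps are pure, and as zero on the other sectors.

Define a morphism $\bb\to\bp'\bp''$ as follows. First split each step into $\be'_r,\be''_r$. Then, in round $r=2,3,\dots$, use crossings to move $\be'_r$ to the left of $\be''_{r-1},\dots,\be''_1$. After round $r$, the first $2r$ steps occupy the nodes of the first $r$ original steps, and the steps $\be'_1,\dots,\be'_r$ are not changed again. So the pure sector can be reached only from a sector in which, for all $r$, the first $r$ steps contain at least as many nodes of component $0$ as they do in $\bp$. These inequalities define a partial order on the sectors.

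If we start in $\bp$ and end in the pure sector, then equality holds for all $r$, so all steps are pure after each round. They are then pure after each crossing as well, because a round changes each $\be''_i$ at most once. So this component of the morphism is a power of $q$ times the identity. Reversing the construction gives a morphism $\bq'\bq''\to\bb'$ with the corresponding properties.

Compose these two morphisms with $\tilde f\tilde g$. The result lies in $J_t$. Its image under $\Phi_t$ is a unit multiple of $f\otimes g$, plus elements of $S_0(t)^\vee\otimes S_1(d-t)$ belonging to strictly larger pairs of sectors. The first inclusion follows by downward induction. For the second, take $f$ arbitrary and $g\in S_1(d-t)^\vee$. Then $\tilde g$ can be chosen to kill all tableaux whose second half is not pure, so $\tilde f\tilde g$ vanishes on $V_{t'}$ for $t'>t$. The rest of the argument is the same.
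\end{proof}

\begin{Theorem}\label{TFilt}
The map $\Phi_t$ induces an isomorphism $J_t/J_{t+1}\to S_0(t)^\vee\otimes S_1(d-t)$.
\end{Theorem}

\begin{proof}
Write $L=\Phi_t(J_t)$ and $L'=\Phi_t(J'_t)$, and let $L_0\subseteq L$ and $L'_0\subseteq L'$ be the lattices of Lemma~\ref{LSort}. By Proposition~\ref{PIso} and Lemma~\ref{LTrace}, the trace with coefficients $\varsigma_\la$ takes values in $\cO$ on $D$. The product $J_tJ'_t$ is killed by every $\Phi_{t'}$ with $t'\ne t$. So this trace gives an $\cO$-valued pairing between $L$ and $L'$.

By Lemma~\ref{LSchur}(ii), the lattices $L_0$ and $L'_0$ are dual for a second trace. Since $h_\la=h_{\la^0}h_{\la^1}$, the coefficients of the two traces agree up to units. The determinants of the two pairings on $L_0\times L'_0$ differ by a product of powers of these units. So the first pairing also has unit determinant on $L_0\times L'_0$, and this forces $L=L_0$.
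\end{proof}

To obtain Theorem~\ref{TB}, take $\cO=\F[[\hbar]]$, $q=1+\hbar$ and $v_k=\zeta_kq^{1/a_k}$, where $\zeta_k$ is a primitive $a_k$th root of unity. The quotients $J_t/J_{t+1}$ are free, so the chain of ideals survives reduction modulo $\hbar$. By Proposition~\ref{PIso}, this reduction of $D$ is $D(n,d)_\Z\otimes\F$.

\subsection{Simple modules}
Let $L(\mu)$ denote the simple module of highest weight $\mu$ over a Schur algebra. A partition is \emph{$a$-restricted} if consecutive parts differ by less than $a$.

\begin{Corollary}\label{CSimple}
For $0\le t\le d$, consider the simple modules $L(\mu)\boxtimes L(\nu)$ over $S_0(t)_\F\otimes S_1(d-t)_\F$ for which $\mu$ is $a_0$-restricted. Their pullbacks along the $\Phi_t$ form a complete irredundant set of simple $D_\F$-modules.
\end{Corollary}

\begin{proof}
The Schur functor does not kill $L(\mu)$ when $\mu$ is restricted. So the ideal $S_0(t)^\vee\otimes S_1(d-t)$ acts non-trivially on these modules; for $a_0=1$ only $t=0$ occurs. They therefore remain absolutely simple and pairwise non-isomorphic over $J_t$. As $J_{t+1}$ kills them, they also determine $t$. Their number is
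\[
\sum_t|\Par^{a_0-1}(t)|\,|\Par^{a_1}(d-t)|=|\Par^{e-1}(d)|,
\]
so the list is complete by Theorem~\ref{TMorita}.
\end{proof}

\section{Quantum Turner doubles}\label{SQuantum}

Let $\cO$ be a complete discrete valuation ring with a unit $v$ whose image in $\F$ has quantum characteristic $r\ge2$, and suppose that $[m]_v\ne0$ for $m\ne0$. Put $q=v^r$ and $\hbar=[r]_v$. Then $\cO$ is of kind (L), and Section~\ref{STwo} applies to two clusters of size $r$, with $v_0=v_1=v$.

\subsection{Two clusters of equal size}

\begin{Proposition}\label{PQuantum}
\begin{enumerate}
\item[(i)] $\DD(n,m)$ is $\cA$-free and has a chain of ideals with quotients $S_v(n,f)^*\otimes S_v(n,m-f)$, for $0\le f\le m$.
\item[(ii)] Let $n\ge m$. For each pair of $r$-cores $\rho^0,\rho^1$ and each $d\ge0$ with $|\rho^0|+|\rho^1|+rd=m$, choose any charges which give a $d$-clustering of sizes $(r,r)$. Then $\DD(n,m)\otimes_\cA\cO$ is the direct product of the resulting cluster doubles.
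\end{enumerate}
\end{Proposition}

\begin{proof}
By truncation, we may assume that $n\ge m$ in (i) as well. Let $\DD'$ be the image of $\DD(n,m)\otimes\cO$ in $\bigoplus_fS_v(n,f)_\cO\otimes S_v(n,m-f)_\cO$. By Lemma~\ref{LSchur}, the product $\prod D$ in (ii) lies in the same algebra. We first show that $\DD'\subseteq\prod D$.

In the word basis of tensor space, a Hecke split is a sum of shuffles, and a Hecke merge contributes a factor $v$ for each inversion. So the coproduct of a split is the sum of the tensor products of splits. The coproduct of a merge is the sum of the tensor products of merges, with a factor $v$ for each pair $(u,u')$ in components $(1,0)$. The weight idempotents and the coproducts of splits thus lie in $\prod D$. So do the $\varpi_i$, because for $r\ge2$ the label of a single node determines its component.

Put $\dot c=c-1$ for a node of component $0$, and $\dot c=c$ for a node of component $1$. Apart from a constant power of $v$, the coproduct of a Hecke merge is the merge of $D$ multiplied by
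\begin{equation}\label{ERatio}
\prod_{u\in X,\,u'\in Y}\frac{U(c',\dot c)\,U(c'-1,\dot c)}{U(c',c)\,U(\dot c',\dot c)}.
\end{equation}
For components $(0,0)$ and $(1,1)$, this follows from \eqref{EKernel}--\eqref{EU}. For $(1,0)$ the factor is $1$. For $(0,1)$ it is $U(c'-1,c-1)/U(c',c)$, which equals $v^{-1}q$ if both nodes are affine and $v^{-1}$ otherwise, as required.

Since $A^-_{k,i}=A_{k,i+1}$ for $i\le r-2$, induction on $i$ shows that the coefficients of $A_{0,i}A_{1,i}$, of $A^-_{0,i}A_{1,i}$ and of $A^-_{0,i}A^-_{1,i}$ are dots of $D$. These give the symmetric functions, in each residue class, of the families $z(c)$, $z(\dot c)$ and $z(c-1)$. So \eqref{ERatio} belongs to the algebra generated by the dots. This proves that $\DD'\subseteq\prod D$.

Let $I(f)\subseteq S_v(n,f)$ be the ideal spanned by the maps which factor through $H_f(v)$. The proof of Lemma~\ref{LSchur}(ii) shows that $I(f)\cong S_v(n,f)^*$ over $\cA$. Filter $\DD(n,m)$ by the vanishing of the components with index less than $f$. The proof of Lemma~\ref{LSort} applies over $\cA$, with sizes in place of labels. Splits and merges are lifted by their coproducts, and the $\varpi_i$ force the thin steps to be pure. So the $f$th quotient $L_f$ contains $I(f)\otimes S_v(n,m-f)$. By Theorem~\ref{TFilt}, over $\cO$ this is the whole $f$th quotient of $\prod D$. Hence $\DD'=\prod D$.

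Apply this to the completion of $\cA$ at the $r$th cyclotomic polynomial, for each $r\ge2$. It shows that $L_f=I(f)\otimes S_v(n,m-f)$ at these primes. At every other prime of height one, all non-zero quantum integers are units, so $I(f)=S_v(n,f)$ and the equality is clear. A free $\cA$-module is the intersection of its localizations at the primes of height one. So the equality holds over $\cA$, which proves (i). Finally, $\DD(n,m)\otimes\cO\to\DD'$ is a surjection of free modules of the same rank, which proves (ii).
\end{proof}

\subsection{Inserting runners}

\begin{Theorem}\label{TQuantum}
Let $\rho$ have a $d$-clustering of sizes $(a,b)$, and let $r\ge\max(a,b,2)$. For every sufficiently large $n$ there is an $m$ such that $R$ is Morita equivalent to a direct factor of $\DD(n,m)\otimes_\cA\cO$.
\end{Theorem}

\begin{proof}
If $a=b=r$, this follows from Theorem~\ref{TMorita} and Proposition~\ref{PQuantum}. Otherwise, put $N_0=\lfloor(n-\kappa_0)/a\rfloor$ and $N_1=\lfloor(n+\kappa_1)/b\rfloor$. Add $r-a$ runners on the left of the abacus, with beads exactly in the rows less than $-N_0$. Add $r-b$ runners on the right, with beads exactly in the rows less than $N_1$. This turns $\rho$ into a $2r$-core $\tilde\rho$, and it maps $\Par_{\rho,d}$ bijectively to the set $\Sigma\subseteq\Par_{\tilde\rho,d}$ of partitions with no weight on the new runners. Let $\tilde R$ be the cyclotomic KLR algebra over $\cO$ for $(\tilde\rho,d)$. For large $n$, the core $\tilde\rho$ has two $d$-clusterings.

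The first has sizes $(r-a,e,r-b)$, with zeros omitted. Its new clusters have empty cores. Fix a color adjacent to the cluster of size $e$. Consider the types of this color in which every non-empty step is a single node of that cluster. Their tableaux are the standard tableaux with shapes in $\Par_{\rho,d}$. By Proposition~\ref{PIso}, the morphisms between these types are generated by dots and crossings. The dots are the polynomials in the $y_i$. By the table in \S\ref{SSGen}, the crossings are the operators \eqref{ESemi}, up to signs which depend only on residues. So these morphisms form the algebra $R$. By Theorem~\ref{TMorita}, there is a projective $\tilde R$-module $P$ with $\End(P)^{\rm op}\cong R$, whose constituents over $K$ are indexed by $\Sigma$. It has $|\Par^{e-1}(d)|$ isomorphism classes of indecomposable summands.

The second clustering has sizes $(r,r)$. From now on, components refer to this clustering, and we put $m=|\tilde\rho^0|+|\tilde\rho^1|+rd$. We claim that $\xi\in\Par_{\tilde\rho,d}$ lies in $\Sigma$ if and only if both $\xi^0$ and $(\xi^1)'$ have at most $n$ rows.

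The number of rows of a partition is the number of beads after its first hole. Let $r>a$. If there is no weight on the new left runners, then $\xi^0$ has $aN_0+\kappa_0\le n$ rows. Otherwise one of these runners has a hole in a row less than $-N_0$, and $\xi^0$ has at least $a(N_0+1)+\kappa_0>n$ rows. If $r=a$, the size of $\xi^0$ is bounded independently of $n$. The argument for $\xi^1$ is the same, counting the holes before the last bead. This proves the claim.

By Theorem~\ref{TMorita} and Proposition~\ref{PQuantum}, the algebra $\tilde R$ is Morita equivalent to a direct factor of $\DD(\max(n,m),m)\otimes\cO$. Truncation to the weights with $n$ parts gives a projective $\tilde R$-module $P'$ such that $\End(P')^{\rm op}$ is a direct factor of $\DD(n,m)\otimes\cO$. In the notation of Corollary~\ref{CSimple}, the projective cover of $L(\mu)\boxtimes L(\nu)$ is a summand of $P'$ exactly when $\mu$ and $\nu$ have at most $n$ rows. By the claim, this means that $(\mu,\nu')\in\Sigma$.

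The simple module $L(\mu)\boxtimes L(\nu)$ occurs in the reduction of the irreducible module of shape $(\mu,\nu')$. So, if its projective cover is a summand of $P$, then $(\mu,\nu')\in\Sigma$. Hence every indecomposable summand of $P$ is a summand of $P'$.

A partition is $r$-restricted exactly when its consecutive beads are at most $r$ apart. So the first component of an element of $\Sigma$ is $r$-restricted exactly when the first component of the corresponding element of $\Par_{\rho,d}$ is $a$-restricted. The number of isomorphism classes of indecomposable summands of $P'$ is therefore
\[
\sum_t|\Par^{a-1}(t)|\,|\Par^b(d-t)|=|\Par^{e-1}(d)|.
\]
Thus $P$ and $P'$ have the same indecomposable summands, and their endomorphism algebras are Morita equivalent.
\end{proof}

To deduce Theorem~\ref{TC}, combine clusters until only two remain. Apply Theorem~\ref{TQuantum} with $r=e$, $\cO=\F[[\eta]]$ and $v=\bar v+\eta$, and reduce modulo $\eta$. The algebra $R\otimes\F$ is the given block of the Hecke algebra. It is indecomposable, so the corresponding direct factor of $\DD(n,m)\otimes_\cA\F$ is a block. The last assertion of Theorem~\ref{TC} follows from Lemma~\ref{LScopes}.

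\begin{thebibliography}{SVV}

\bibitem[BK1]{BK} J. Brundan and A. Kleshchev, Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras, \emph{Invent. Math.} \textbf{178} (2009), 451--484.

\bibitem[BK2]{BK2} J. Brundan and A. Kleshchev, Graded decomposition numbers for cyclotomic Hecke algebras, \emph{Adv. Math.} \textbf{222} (2009), 1883--1942.

\bibitem[CM]{CM} J. Chuang and H. Miyachi, Runner removal Morita equivalences, in: \emph{Representation Theory of Algebraic Groups and Quantum Groups}, Progr. Math. 284, Birkh\"auser, 2010.

\bibitem[CR]{CR} J. Chuang and R. Rouquier, Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification, \emph{Ann. of Math.} \textbf{167} (2008), 245--298.

\bibitem[DG]{DG} S. Doty and A. Giaquinto, Presenting Schur algebras, \emph{Int. Math. Res. Not.} (2002), 1907--1944.

\bibitem[EK1]{EK1} A. Evseev and A. Kleshchev, Turner doubles and generalized Schur algebras, \emph{Adv. Math.} \textbf{317} (2017), 665--717.

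\bibitem[EK2]{EK2} A. Evseev and A. Kleshchev, Blocks of symmetric groups, semicuspidal KLR algebras and zigzag Schur--Weyl duality, \emph{Ann. of Math.} \textbf{188} (2018), 453--512.

\bibitem[EM]{EM} A. Evseev and A. Mathas, Content systems and deformations of cyclotomic KLR algebras of type $A$ and $C$, \emph{Ann. Represent. Theory} \textbf{1} (2024).

\bibitem[HM]{HM} J. Hu and A. Mathas, Seminormal forms and cyclotomic quiver Hecke algebras of type $A$, \emph{Math. Ann.} \textbf{364} (2016), 1189--1254.

\bibitem[JM]{JM} G. James and A. Mathas, Equating decomposition numbers for different primes, \emph{J. Algebra} \textbf{258} (2002), 599--614.

\bibitem[Jo]{Jo} T. Jost, Morita equivalence for blocks of Hecke algebras of symmetric groups, \emph{J. Algebra} \textbf{194} (1997), 201--223.

\bibitem[KK]{KK} S.-J. Kang and M. Kashiwara, Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras, \emph{Invent. Math.} \textbf{190} (2012), 699--742.

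\bibitem[KL]{KL} M. Khovanov and A. Lauda, A diagrammatic approach to categorification of quantum groups I, \emph{Represent. Theory} \textbf{13} (2009), 309--347.

\bibitem[KM]{KM} A. Kleshchev and R. Muth, Generalized Schur algebras, \emph{Algebra Number Theory} \textbf{14} (2020).

\bibitem[LLT]{LLT} A. Lascoux, B. Leclerc and J.-Y. Thibon, Hecke algebras at roots of unity and crystal bases of quantum affine algebras, \emph{Comm. Math. Phys.} \textbf{181} (1996), 205--263.

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Affine Hecke Algebras and Orthogonal Polynomials}, Cambridge University Press, 2003.

\bibitem[MM]{MM} R. Maksimau and A. Minets, KLR and Schur algebras for curves and semi-cuspidal representations, arXiv:2010.01419.

\bibitem[Ma]{Ma} A. Mathas, \emph{Iwahori--Hecke Algebras and Schur Algebras of the Symmetric Group}, Amer. Math. Soc., 1999.

\bibitem[MS]{MS} V. Miemietz and C. Stroppel, Affine quiver Schur algebras and $p$-adic $GL_n$, \emph{Selecta Math.} \textbf{25} (2019).

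\bibitem[MW]{MW} D. Munasinghe and B. Webster, Steadied Khovanov--Lauda--Rouquier algebras and local models for blocks, arXiv:2503.02212.

\bibitem[Q]{Qin} T. Qin, Subdivision and runner removal theorems, arXiv:2602.22494.

\bibitem[R]{R} R. Rouquier, 2-Kac--Moody algebras, arXiv:0812.5023.

\bibitem[Sc]{Sc} J. Scopes, Cartan matrices and Morita equivalence for blocks of the symmetric groups, \emph{J. Algebra} \textbf{142} (1991), 441--455.

\bibitem[SVV]{SVV} P. Shan, M. Varagnolo and E. Vasserot, On the center of quiver Hecke algebras, \emph{Duke Math. J.} \textbf{166} (2017), 1005--1101.

\bibitem[SW]{SW} C. Stroppel and B. Webster, Quiver Schur algebras and $q$-Fock space, arXiv:1110.1115.

\bibitem[T]{T} W. Turner, Rock blocks, \emph{Mem. Amer. Math. Soc.} \textbf{202} (2009), no. 947.

\end{thebibliography}

\end{document}
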